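\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ev}{\operatorname{ev}}
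\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Wall-crossing functors and quantum monodromy}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove the monodromy conjecture of Bezrukavnikov and Okounkov for conical symplectic resolutions that carry a Hamiltonian torus action with finitely many fixed points. That is, we show that the derived equivalences produced by quantization in positive characteristic act on equivariant K-theory by parallel transport for the quantum connection. The proof treats all such resolutions at once, and uses no presentation of the variety as a quotient.
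\end{quote}
}

\section{Introduction}
In this paper we compare two actions of the fundamental groupoid of the complement of a hyperplane arrangement, both attached to a conical symplectic resolution $\fM$.

The first comes from representation theory. Braden, Licata, Proudfoot, and Webster showed that twisting functors, which change the parameter of a quantization, make the Deligne groupoid of the discriminantal arrangement act on hypertoric category $\cO$ \cite[\S 8]{BLPW}. This was extended to other resolutions in \cite{BPW}. In large positive characteristic the arrangement becomes periodic and the quantizations become Azumaya algebras. The same functors then give equivalences between derived categories of coherent sheaves, called {\bf wall-crossing functors}; their relation to category $\cO$ is worked out in \cite{Lo}.

The second action comes from counting rational curves: it is the monodromy of the {\bf quantum connection} of $\fM$. Bezrukavnikov and Okounkov conjectured that the first action categorifies the second \cite{BMO,ABM,Ok}. The model for the conjecture is the Springer resolution, where both sides can be written down.

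\begin{theorem}\label{springer}
Let $\fM$ be the cotangent bundle of a flag variety.
\begin{enumerate}\setlength{\itemsep}{-2pt}
\item Each alcove of the affine Weyl group determines a tilting bundle on $\fM$. The wall-crossing functors generate an affine braid group action, which factors on equivariant K-theory through the affine Hecke algebra \cite{BM}.
\item The quantum connection of $\fM$ is the affine Knizhnik--Zamolodchikov connection, so its monodromy also factors through the affine Hecke algebra \cite{BMO}.
\end{enumerate}
\end{theorem}

For a general resolution there is no Hecke algebra to mediate between the two sides. We work in the generality in which category $\cO$ is defined \cite{BLPW2}: we assume only that $\fM$ has a Hamiltonian action of $\bT=\C^\times$ with finitely many fixed points, commuting with the conical action of $\bS=\C^\times$.

The quantum connection lives on $\fp:=H^2(\fM;\C)$. In the large radius region, Iritani's Gamma class attaches a flat section $\Psi(t)F$ to each class $F$ in equivariant K-theory. Every flop $\fM'$ of $\fM$ has its own large radius region and its own map $\Psi'(t)$. Deforming the two varieties until they coincide gives an isomorphism $\Phi$ between their equivariant cohomology groups.

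Quantization in characteristic $\ell$ produces tilting bundles $E=\bigoplus E_i$ on $\fM$ and $E'=\bigoplus E_i'$ on $\fM'$, and hence a derived equivalence taking $E_i$ to $E'_i$. We use only two features of these bundles. They are {\bf Frobenius bundles}, a condition on their weights at the fixed points (Definition \ref{frobenius}), and they are {\bf matched}, meaning that they agree after deformation (Definition \ref{matched}). A Frobenius bundle has a slope, which lies in an alcove of an explicit periodic arrangement in $\fp_\R$. We write $\ii=\sqrt{-1}$.

\begin{theorem}\label{main}
Let $E$ and $E'$ be matched Frobenius bundles on $\fM$ and $\fM'$, with slope in the alcove $\fa$.
\begin{enumerate}\setlength{\itemsep}{-2pt}
\item Both $\Psi$ and $\Psi'$ continue analytically to the tube $\fp_\R+2\pi\ii\,\fa$ (Proposition \ref{analytic}).
\item On this tube, $\Phi\,\Psi(t)[E_i]=\Psi'(t)[E_i']$ for all $i$. Thus parallel transport from $\fM$ to $\fM'$ through the tube is the map on K-theory induced by the derived equivalence (Theorem \ref{transport}).
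\item Given such bundles for all alcoves and flops, the monodromy representation of the quantum connection is the action on K-theory of the wall-crossing functors and line bundles. In particular, it is defined over the representation ring of $\bT\times\bS$ (Corollary \ref{monodromy}).
\end{enumerate}
\end{theorem}

The proof compares the two sides of Part (2) as functions of the equivariant parameters. A count of sections of an $\fM$-bundle over an orbifold line shows that their ratio is entire. The weights of a Frobenius bundle offset the decay of the Gamma class, so the ratio grows slowly. A Liouville argument then forces it to be the identity.

\begin{remark}
Earlier results concern particular families. Besides Theorem \ref{springer}, the quantum connection of a hypertoric variety was computed by McBreen and Shenfeld \cite{MS}, and the analogue of Part (2) for toric wall-crossing is due to Coates, Iritani, and Jiang \cite{CIJ}. Bezrukavnikov and Okounkov announced the conjecture for quiver varieties with isolated fixed points \cite{Ok}. The monodromy for quiver varieties has been studied through quasimaps and elliptic stable envelopes in \cite{AO,Sm,Zh}.
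\end{remark}

\begin{remark}
Several of our ideas come from that literature. Recognizing the monodromy by its growth in the equivariant parameters is the strategy of Bezrukavnikov and Okounkov, and cancellation of poles is central to \cite{AO}. Proposition \ref{poles} is a fractional version of the shift operator calculation of \cite{OP,BMO,MO}, whose link with the Gamma class is due to Iritani \cite{Ir2}. Lemma \ref{degrees} combines the weight estimates of Teleman \cite{Te} with a numerical form of Losev's highest weight theory \cite{Lo}.
\end{remark}

\begin{remark}
The conjecture is also expected to hold when there is no torus with isolated fixed points, and we do not prove that case. We also do not construct the tilting bundles. As in the conjecture itself, they are part of the input; we recall their origin in Section \ref{sec:frobenius}.
\end{remark}

\section{Symplectic resolutions}
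In this section we fix notation and prove a rigidity lemma for operators on cohomology.

\subsection{Fixed points}
Let $\nu:\fM\to\fM_0$ be a conical symplectic resolution of dimension $2d$. Thus $\nu$ is projective and birational, $\fM_0=\Spec\C[\fM]$, and $\bS$ contracts $\fM_0$ to a point $o$ and scales the symplectic form nontrivially. Let $\bT$ act as in the introduction, with finite fixed point set $\cI$.

Put $G:=\bT\times\bS$, let $(a,b)$ be the coordinates on its Lie algebra, and put $x:=e^{2\pi\ii a}$ and $v:=e^{2\pi\ii b}$. A tangent weight at $p\in\cI$ has the form $w=m_wa+c_wb$ with $m_w\neq0$. These weights come in pairs $(w,h-w)$, where $h$ is a fixed multiple of $b$. Put
$$N_p:=\sum_{m_w>0}m_w .$$

For a closed invariant subset $Z\subset\fM$, let $K(Z)$ and $H(Z)$ be the $G$-equivariant K-theory and complex cohomology of $\fM$ with supports in $Z$. We regard a class in either group as the vector of its restrictions to $\cI$, which are functions of $(a,b)$. In these coordinates the Chern character, normalized by powers of $2\pi\ii$, is the identity map. Operators are written as $\cI\times\cI$ matrices unless another basis is specified.

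Recall that $\fp$ is spanned by Chern classes of line bundles \cite[\S 2.1]{Lo}. We linearize a basis of line bundles, and so regard each $t\in\fp$ as an equivariant class. Define $\mu_p\in H_2(\fM;\Q)$ by
$$t|_p\equiv(t,\mu_p)\,a\pmod b.$$

\subsection{Attracting sets}\label{sec:attracting}
Call $\xi\in\Q^2\subset\operatorname{Lie}G$ {\bf generic} if no tangent weight at a point of $\cI$ vanishes on it. A positive multiple of $\xi$ is then a cocharacter $\sigma$ with fixed sets $\cI$ in $\fM$ and $\{o\}$ in $\fM_0$. Put
$$\fM(\xi):=\{y\in\fM\mid \lim_{c\to0}\sigma(c)y\text{ exists}\},\qquad \fM^\pm:=\fM(\pm1,0).$$
The set $\fM(\xi)$ is the preimage of the analogous closed subset of $\fM_0$, and it is all of $\fM$ for suitable $\xi$.

It is paved by the Bia{\l}ynicki-Birula cells $C_p$, ordered by the weights of an ample line bundle. The closures of the cells give bases of $K(\fM(\xi))$ and $H(\fM(\xi))$. The matrices of restrictions of these bases are triangular, with diagonal entries
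\begin{equation}\label{diagonal}
\prod_{w(\xi)<0}\big(1-e^{-2\pi\ii w}\big)\qquad\text{and}\qquad\prod_{w(\xi)<0}w .
\end{equation}
In these bases the Chern character is holomorphic and invertible at $(a,b)=(0,0)$.

The modules $H(\fM^\pm)$ also have {\bf stable bases} \cite[\S 3]{MO}. Their matrices of restrictions $\Sigma_+$ and $\Sigma_-$ are triangular for opposite orders, and $a^{-d}\Sigma_\pm$ tends to an invertible diagonal matrix as $a\to\infty$.

\begin{lemma}\label{rigidity}
Fix $b$. Let $\Theta(a)$ be a matrix such that both $\Sigma_\pm^{-1}\Theta\Sigma_\pm$ are polynomial in $a$. If $\Theta$ tends to a diagonal matrix $\Delta$ as $a\to\infty$ along some ray, then $\Theta=\Delta$.
\end{lemma}

\begin{proof}
The polynomials $\Sigma_\pm^{-1}\Theta\Sigma_\pm$ tend to $\Delta$ along the ray, so they equal $\Delta$. Hence $\Theta=\Sigma_\pm\Delta\Sigma_\pm^{-1}$ is triangular for two opposite orders, with diagonal $\Delta$.
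\end{proof}

\subsection{Flops}\label{sec:flops}
Let $\sM\to\fp$ be the universal Poisson deformation of $\fM$, and put $\sM_0:=\Spec\C[\sM]$. By a theorem of Namikawa \cite{Na} (see also \cite[\S 2.1]{Lo}), finitely many hyperplanes cut $\fp_\R$ into chambers, each of which is the ample cone of a simultaneous resolution $\sM'\to\sM_0$. We call its central fiber $\fM'$ a {\bf flop} of $\fM$. It is a conical symplectic resolution of $\fM_0$, possibly isomorphic to $\fM$.

The families $\sM$ and $\sM'$ agree outside codimension two. Their $\bT$-fixed loci are disjoint unions of sections over $\fp$. This identifies the fixed points of $\fM'$ with $\cI$, preserving the $\bT$-weights of the tangent spaces.

A {\bf Steinberg operator} is a map $S:H(\fM)\to H(\fM')$ given by a complex linear combination of $2d$-dimensional components of $\fM\times_{\fM_0}\fM'$. It preserves degrees and takes $H(\fM(\xi))$ to $H(\fM'(\xi))$. Its entries are homogeneous rational functions of degree zero, whose denominators are products of tangent weights. Its restriction to the line $b=0$ is therefore a constant matrix $S^0$, which is also its limit as $a\to\infty$. By Lemma \ref{rigidity}, the linear map $S\mapsto S^0$ is injective.

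Restrict both families to a generic line in $\fp$, and specialize the graph of the isomorphism between their general fibers. This gives a Steinberg operator $\Phi:H(\fM)\to H(\fM')$. Specialization commutes with restriction to the $\bT$-fixed sections, so $\Phi^0=1$. By Lemma \ref{rigidity}, these operators are compatible with composition. In particular $\Phi^{-1}$ is again a Steinberg operator.

\begin{lemma}\label{divisors}
We have $\Phi(1)=1$. If $L$ is an equivariant line bundle on $\sM$ and $L'$ is its strict transform on $\sM'$, then $\Phi(c_1(L))=c_1(L')$.
\end{lemma}

\begin{proof}
Both formulas hold modulo $b$. This proves the first, and shows that the difference in the second is $\kappa b$ for some $\kappa\in\C$. Over the smooth locus of $\fM_0$, the correspondence is the diagonal and $L=L'$. Thus $\kappa b$ is a combination of exceptional divisors of $\fM'$. These are linearly independent in ordinary cohomology, so $\kappa=0$.
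\end{proof}

We lift $t\in\fp$ to the equivariant class $\Phi(t)$ on $\fM'$. The classes $\mu_p$ are then the same for all flops.

\begin{definition}
A {\bf wall} is a hyperplane
$$\Big\{s\in\fp_\R\ \Big|\ (s,\mu_p-\mu_q)+\tfrac12(N_p-N_q)=k\Big\},$$
where $k\in\Z$ and $\mu_p\neq\mu_q$. A {\bf complex wall} is $2\pi\ii$ times the complexification of a wall. An {\bf alcove} is a component $\fa$ of the complement of the walls, and its {\bf tube} is $\fp_\R+2\pi\ii\,\fa$. The {\bf large radius region} of $\fM$ is the set of $t\in\fp$ for which $-\operatorname{Re}t$ is ample.
\end{definition}

Tubes are convex and miss the complex walls. Many of our walls are spurious, in the sense that nothing happens when one crosses them; this does no harm.

\section{The quantum connection}
In this section we construct the flat sections $\Psi(t)F$ and control their poles in the equivariant parameters.

\subsection{The connection defined}
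For a nonzero curve class $\beta$, the virtual class of $\overline M_{0,2}(\fM,\beta)$ defines an operator $\ev_{2*}\ev_1^*$ on $H(\fM)$. It equals $bS_\beta$, where $S_\beta$ is a Steinberg operator given by a multiple of the reduced virtual class \cite{BMO}, \cite[\S 7.2]{MO}. The fundamental class axiom gives $S_\beta(1)=0$. For $D\in\fp$, the {\bf quantum connection} is
$$\nabla_D=\partial_D+D+bQ_D(t),\qquad Q_D(t):=\sum_\beta(D,\beta)\,e^{(t,\beta)}S_\beta .$$

It has the formal fundamental solution $P(t)e^{-t}$, where
$$P(t)=\sum_\beta e^{(t,\beta)}P_\beta,\qquad P_0=1,\qquad P_\beta=\ev_{2*}\frac{\ev_1^*}{-1-\psi_1}\quad(\beta\ne0),$$
and $P_\beta$ is interpreted by localization as a rational function of $(a,b)$ \cite{Gi}, \cite[\S 2]{Ir2}. Flatness amounts to the recursion
\begin{equation}\label{recursion}
\big((D,\beta)+\ad D\big)P_\beta=-b\sum_{\beta'\neq0}(D,\beta')S_{\beta'}P_{\beta-\beta'}.
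\end{equation}
We put $S_\beta=P_\beta=0$ if $\beta\in H_2(\fM;\Q)$ is not the class of an effective curve or zero. Following Iritani \cite{Ir1}, let $\hG$ be the diagonal matrix with entries $\hG_p=\prod_w\Gamma(1+w)$, and define
$$\Psi(t):=P(t)\,e^{-t}\,\hG .$$

\subsection{Cancellation of poles}
Both $P$ and $\hG$ have many poles. We now show that they cancel when $\Psi$ is applied to a K-theory class with suitable support.

Fix a generic $\xi$. For $\delta\in H_2(\fM;\Q)$ and $p\in\cI$, define $\beta_p$ by $(t,\beta_p)=(t,\delta)+t|_p(\xi)$. Let $1_p$ be the coordinate vector at $p$. Then $\Psi(t)F=\sum_\delta e^{(t,\delta)}\Psi_\delta F$, where
$$\Psi_\delta F:=\sum_{p\in\cI}e^{-t|_p+t|_p(\xi)}\;\hG_p\;F|_p\;P_{\beta_p}(1_p).$$

\begin{proposition}\label{poles}
If $F\in K(\fM(\xi))$, then $\Psi_\delta F$ is holomorphic at $(a,b)=\xi$.
\end{proposition}

\begin{proof}
Choose $n>0$ such that $\sigma=n\xi$ is a cocharacter, and put $g:=\sigma(e^{2\pi\ii/n})$. Let $\mathbb P$ be the projective line with an orbifold point of order $n$ at $\infty$. Let $u$ be the coordinate at $0$ and $u'$ the orbifold coordinate at $\infty$, so $u=(u')^{-n}$. Form an $\fM$-bundle over $\mathbb P$ by gluing $\fM\times\C_u$ to $[(\fM\times\C_{u'})/(\Z/n)]$ via $y_0=\sigma(u')y_\infty$.

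Let $\cU$ be the moduli stack of stable sections of this bundle, of genus zero and class $\delta$, with one marked point over $0$ and with no components in the fiber over $\infty$. The domain of such a section is $\mathbb P$ with rational trees attached away from $\infty$. The stack $\cU$ has the usual perfect obstruction theory \cite{AGV} and evaluation maps
$$\ev_0:\cU\to\fM,\qquad \ev_\infty:\cU\to\fM^g.$$
Let $G\times\C^\times$ act, with the second factor rotating $\mathbb P$. Write $(\eta,z)$ for its parameters, where $\eta=(a,b)$ and $T_0\mathbb P$ has weight $-z$. The action on the fiber over $0$ has parameter $\eta$, and the action on the fiber over $\infty$ has parameter $\eta-z\xi$.

Let $\gamma$ be a class in the completed $G$-equivariant cohomology of $\fM^g$, supported on $\fM^g\cap\fM(\xi)$. Define
$$I(\gamma):=\ev_{0*}\big(\ev_\infty^*\gamma\cap[\cU]^{\rm vir}\big)\big|_{z=1}$$
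by virtual localization \cite{GP}. We compute it in two ways.

First use the whole torus. A fixed point of $\cU$ is the constant section at some $p\in\cI$, together with a tree over $0$. The class $t$ has degree $-t|_p(\xi)$ on the constant section, so the tree has class $\beta_p$. A tangent weight $w$ at $p$ gives a line bundle on $\mathbb P$. Put $l_w:=\lfloor-w(\xi)\rfloor$. Then $H^0$ of this line bundle has weights $w+jz$ for $0\le j\le l_w$, and $H^1$ has weights $w+jz$ for $l_w<j<0$. At $z=1$,
$$\frac{w}{e(H^0-H^1)}=\frac{\Gamma(1+w)}{\Gamma(1+w+l_w)}.$$
The factors $w$ in the numerator come from requiring the tree, or the marked point if there is no tree, to meet the section. Smoothing the node contributes $1/(-z-\psi_1)$. Moving the node along $\mathbb P$ cancels against the condition that the marked point lie over $0$. Hence
\begin{equation}\label{count}
I(\gamma)=\sum_p\frac{\gamma|_p(\eta-\xi)}{\prod_w\Gamma(1+w+l_w)}\;\hG_p\;P_{\beta_p}(1_p).
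\end{equation}

Next use only the subgroup $\rho\cong\C^\times$ whose Lie algebra is spanned by $(\xi,1)$. Over $\mathbb P\smallsetminus\{0\}$, a $\rho$-fixed section is constant in the chart at $\infty$, with some value $y\in\fM^g$. Since it extends over $0$, the limit of $\sigma(c)y$ as $c\to\infty$ exists. If also $y\in\fM(\xi)$, then the orbit of $y$ has complete closure, so $y\in\nu^{-1}(o)$.

It follows that $\cU^\rho\cap\ev_\infty^{-1}(\fM(\xi))$ is proper. Indeed, in a one-parameter family the point $y$ has a limit. This extends the family over $\mathbb P\smallsetminus\{0\}$, and stable reduction then adds components only over $0$. No weight of the virtual normal bundle of $\cU^\rho$ vanishes at $(\xi,1)$. So each entry of $I(\gamma)$ is an integral with proper support of a class with no pole at $\eta=\xi$, and is therefore a formal power series in $\eta-\xi$.

It remains to choose $\gamma$. Decompose $F|_{\fM^g}=\sum F_\zeta$ according to the eigenvalues $\zeta$ of $g$. The class $\sum\zeta\operatorname{ch}(F_\zeta)$ has the required support, and its restriction to $p$, evaluated at $\eta-\xi$, is $F|_p(\eta)$. Moreover
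$$1+w(\eta)+l_w=w(\eta-\xi)+\big(1+w(\xi)+l_w\big).$$
The constant in parentheses lies in $(0,1]$ and depends only on the eigenvalue $e^{2\pi\ii w(\xi)}$. Thus $\prod_w\Gamma(1+w+l_w)$ is the restriction of a characteristic class of the eigenbundles of $g$ on $T\fM|_{\fM^g}$. Let $\gamma$ be the product of these two classes with $e^{-t}$. Then \eqref{count} reads $I(\gamma)=\Psi_\delta F$. A meromorphic function with a formal power series expansion at $\xi$ is holomorphic there.
\end{proof}

Let $\mathbf F$ be the matrix of restrictions of the cell basis of $K(\fM(\xi))$. By \eqref{diagonal},
\begin{equation}\label{det}
\det(\hG\mathbf F)=\prod_p\Big(\prod_{w(\xi)>0}\Gamma(1+w)\prod_{w(\xi)<0}\Gamma(1+w)\big(1-e^{-2\pi\ii w}\big)\Big),
\end{equation}
and every factor is holomorphic and nonzero at $\xi$.

\subsection{Analytic continuation}
Before we can transport flat sections, we need to know where the connection is defined. This follows from Proposition \ref{poles} by working to first order in $b$.

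\begin{lemma}\label{product}
The classes $\beta$ with $S_\beta\ne0$ lie on finitely many rays, and for each $D$ the operators $(D,\beta)S_\beta$ form a bounded set. The series $Q_D(t)$ converges on the large radius region, and continues to a meromorphic function on $\fp$ with poles only on complex walls.
\end{lemma}

\begin{proof}
Since $S\mapsto S^0$ is injective, it is enough to treat the entries $S^0_{\beta,pq}$. Since $S_\beta(1)=0$, we may assume that $p\ne q$. By \cite[\S 7.3]{MO}, only unbroken chains from $p$ to $q$ contribute to the $\bT$-equivariant localization of this entry, and the weight of an ample line bundle is strictly monotone along such a chain. Therefore
\begin{equation}\label{unbroken}
S^0_{\beta,pq}=0\qquad\text{if $p\neq q$ and $\mu_p=\mu_q$.}
\end{equation}

Suppose that $\mu_p\ne\mu_q$. For $\beta\neq0$ write $P_\beta=b\dot P_\beta+O(b^2)$. Equation \eqref{recursion} gives
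$$\big((D,\beta)+a(D,\mu_p-\mu_q)\big)\dot P_{\beta,pq}=-(D,\beta)S^0_{\beta,pq}\qquad\text{for all }D.$$
So $S^0_{\beta,pq}$ vanishes unless $\beta=a_0(\mu_q-\mu_p)$ for some nonzero rational $a_0$. In that case
$$\dot P_{\beta,pq}=\frac{a_0S^0_{\beta,pq}}{a-a_0}.$$

Take $\xi=(a_0,0)$, so that $\fM(\xi)=\fM^\pm$ according to the sign of $a_0$. Let $\mathbf F_\pm$ be the corresponding matrix, and put
$$\Omega^\pm:=\partial_b(\hG\mathbf F_\pm)\,(\hG\mathbf F_\pm)^{-1}\big|_{b=0}.$$
By Proposition \ref{poles}, the series $Y:=\Psi(t)\mathbf F_\pm$ is holomorphic at $\xi$, term by term. On $b=0$ it equals $e^{-t}\hG\mathbf F_\pm$, which is invertible at $a_0$ by \eqref{det}. Hence $(\partial_bY)Y^{-1}|_{b=0}$ has no pole at $a_0$. Its $(p,q)$ entry is
$$\sum_\beta e^{(t,\beta)}\dot P_{\beta,pq}+e^{a(t,\mu_q-\mu_p)}\,\Omega^\pm_{pq}.$$
Thus $\Omega^\pm_{pq}$ has at most a simple pole at $a_0$, and for $\beta=a_0(\mu_q-\mu_p)$,
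\begin{equation}\label{residue}
(D,\beta)\,S^0_{\beta,pq}=-(D,\mu_q-\mu_p)\Res_{a=a_0}\Omega^\pm_{pq}.
\end{equation}

Now $\Omega^\pm_{pq}=(\hG_p/\hG_q)\big((\partial_b\mathbf F_\pm)\mathbf F_\pm^{-1}\big)_{pq}$. The second factor is a rational function of $x$, and on $b=0$ we have
$$\hG_p=\prod_{m_w>0}\frac{\pi m_wa}{\sin(\pi m_wa)}.$$
So $\Omega^\pm_{pq}$ is meromorphic, and is multiplied by $(-1)^{N_p-N_q}$ under $a\mapsto a+1$. The numbers \eqref{residue} are therefore bounded.

If they are not all zero, then $\pm(\mu_q-\mu_p)$ is a positive multiple of an effective class for exactly one sign. The $(p,q)$ entry of $Q_D^0(t)$ is then a finite sum of geometric series with ratio $(-1)^{N_p-N_q}e^{\pm(t,\mu_q-\mu_p)}$. This ratio has modulus less than $1$ in the large radius region, and equals $1$ only on complex walls.
\end{proof}

\begin{proposition}\label{analytic}
The series $\Psi(t)$ converges on the large radius region and continues to every tube. For such $t$, the matrices $\Psi(t)^{\pm1}$ are meromorphic in $(a,b)\in\C^2$, with poles on rational affine lines. For generic $\xi$, the map
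$$\Psi(t):K(\fM(\xi))\to H(\fM(\xi)),$$
written in the cell bases, is holomorphic and invertible at both $(0,0)$ and $\xi$.
\end{proposition}

\begin{proof}
Take $D=\theta$ to be the class of an ample line bundle, and write \eqref{recursion} in the cell basis of $H(\fM(\xi))$. For $k>0$, the operator $k+\ad\theta$ is invertible away from the lines $k+\theta|_p-\theta|_q=0$, which miss the origin. On a compact subset of $\C^2$, its inverse has norm $O(1/k)$ for large $k$. After clearing finitely many denominators, Lemma \ref{product} shows that $\sum_{(\theta,\beta)=k}\|P_\beta\|$ grows at most polynomially in $k$.

So $P(t)$ converges on the large radius region, and is holomorphic off those lines. Taking traces in the differential equation gives
\begin{equation}\label{detP}
\det P(t)=\exp\Big(-b\sum_\beta e^{(t,\beta)}\operatorname{tr}S_\beta\Big),
\end{equation}
where the traces are constants. This proves the assertion about poles.

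At the origin, each of $P$, $e^{-t}$, $\hG$, and the Chern character is holomorphic and invertible. At $\xi$, the cell basis of cohomology is equivalent to the fixed point basis by \eqref{diagonal}. Holomorphy there follows from Proposition \ref{poles} and locally uniform convergence, and invertibility follows from \eqref{det} and \eqref{detP}.

Finally, in the cell basis the connection is polynomial in $(a,b)$ and holomorphic on each tube. All of these properties therefore persist under continuation.
\end{proof}

\section{Tilting bundles}
In this section we isolate the properties of tilting bundles that we need, and bound the degrees of the induced maps on K-theory.

By a {\bf tilting generator} we mean a $G$-equivariant vector bundle $E=\bigoplus E_i$, with indecomposable and pairwise non-isomorphic summands, which has no higher self-extensions and generates $D^b\Coh(\fM)$. The classes $[E_i]$ are then a basis of $K(\fM)$.

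\subsection{Frobenius bundles}\label{sec:frobenius}
\begin{definition}\label{frobenius}
Fix an integer $\ell\geq2$. A tilting generator is a {\bf Frobenius bundle} of {\bf slope} $s\in\fp_\R$ if the following two conditions hold.
\begin{enumerate}
\item There are nonzero finite sums $V_i$ of real powers of $x$ such that, for all $p\in\cI$,
\begin{equation}\label{character}
\sum_iV_i\cdot E_i|_p\Big|_{v=1}=x^{(s,\mu_p)}\prod_{m_w>0}\frac{x^{m_w/2}-x^{-m_w/2}}{x^{m_w/2\ell}-x^{-m_w/2\ell}}.
\end{equation}
\item Whenever $\mu_p\ne\mu_q$, the distance from $(s,\mu_p-\mu_q)+\frac12(N_p-N_q)$ to $\Z$ is greater than $|N_p-N_q|/2\ell$.
\end{enumerate}
\end{definition}

The second condition says that $s$ lies in an alcove, and not within $O(1/\ell)$ of its boundary.

\begin{definition}\label{matched}
Tilting generators $E$ on $\fM$ and $E'$ on a flop $\fM'$ are {\bf matched} if, for each $i$, the summands $E_i$ and $E'_i$ extend to equivariant bundles on $\sM$ and $\sM'$ that agree on the common open subset.
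\end{definition}

The bundles in the conjecture of Bezrukavnikov and Okounkov arise as follows \cite{BK,Ka,BM}; see \cite{Lo} for the equivariant setting and its standing assumptions. Reduce $\fM$ modulo a large prime $\ell$. A $\bT$-equivariant Frobenius-constant quantization is an Azumaya algebra on the Frobenius twist of $\fM$, which is an equivariant deformation of the Frobenius pushforward of the structure sheaf. It splits on the formal neighborhood of $\nu^{-1}(o)$.

For regular parameters, the splitting bundle has the form $\bigoplus E_i\otimes V_i$, where the $V_i$ are representations of $\bT$ and $\bigoplus E_i$ extends to a tilting generator that lifts to characteristic zero. The quantization extends over the universal deformation, and does not depend on the resolution over the common open subset. Splitting bundles for two flops therefore differ there by a line bundle, and one normalizes them to be matched.

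\begin{lemma}
These bundles satisfy \eqref{character}, with
$$s=\frac{\sum_i\dim V_i\cdot c_1(E_i)}{\sum_i\dim V_i\cdot\rk E_i}.$$
\end{lemma}

\begin{proof}
Since $\bT$ acts on the Frobenius twist through its $\ell^{\rm th}$ power, we write characters in the variable $x^{1/\ell}$. Let $f$ be the character of the fiber of the splitting bundle at $p$, and let $f_0$ be the product in \eqref{character}. The fiber of the Azumaya algebra has the same character as the fiber of the Frobenius pushforward, so $f(x)f(x^{-1})=f_0(x)^2$.

The zeros of $f$ are thus roots of unity. Since $f$ has real coefficients, its multiset of zeros is closed under inversion. Hence $f$ is a power of $x$ times $f_0$. The exponent is the average weight of the fiber, which is $(s,\mu_p)$ up to a constant independent of $p$. We absorb the constant into the $V_i$.
\end{proof}

\subsection{Degree bounds}\label{sec:degrees}
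Let $E$ and $E'$ be matched. The endomorphism algebras of their extensions agree, since $\sM$ and $\sM'$ agree outside codimension two. Higher cohomology vanishes, so restriction to the central fibers gives an isomorphism $\End(E)\cong\End(E')$ of equivariant $\C[\fM_0]$-algebras. We obtain an equivalence $D^b\Coh^G(\fM)\to D^b\Coh^G(\fM')$ that takes $E_i$ to $E'_i$ and preserves supports in $\fM_0$.

Let $U$ be the induced map on K-theory. It takes $K(\fM(\xi))$ onto $K(\fM'(\xi))$ for every generic $\xi$. As a matrix, $U=\mathbf E'\mathbf E^{-1}$, where $\mathbf E_{pi}=E_i|_p$.

Characters of $\bT$ are constant along the fixed sections, so $\mathbf E=\mathbf E'$ at $v=1$. In particular, if $E$ is a Frobenius bundle, then so is $E'$, with the same $s$ and $V_i$. Assume that this is the case, and let $\fa$ be the alcove containing the slope. We write $\deg$ for the degree of a rational function of $x$, and a bar for the involution that inverts $x$ and $v$.

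\begin{lemma}\label{degrees}
Each $U_{pp}$ tends to a power of $v$ as $x\to\infty$, and also as $x\to0$. For $p\neq q$ and all $s\in\fa$,
$$\deg U_{pq}<(s,\mu_p-\mu_q)+\tfrac12(N_p-N_q),\qquad
\deg\overline{U_{pq}}<-(s,\mu_p-\mu_q)+\tfrac12(N_p-N_q).$$
\end{lemma}

\begin{proof}
Degrees are integers, so by the definition of an alcove we may take $s$ to be the slope. Put
$$\tau_p^\pm:=\pm(s,\mu_p)+\tfrac12(1-\tfrac1\ell)N_p,$$
and let $h_i$ be the top exponent of $V_i$. Shift the $\bT$-weights of $E_i$ by $h_i$. By \eqref{character}, the top weight of $\bigoplus_iE_i|_p$ is then $\tau_p^+$, and it occurs once.

The dual of $E$ is also a tilting generator. The simple modules over its endomorphism algebra give complexes $L_i$, supported on $\nu^{-1}(o)$, with $R\Gamma(E_j\otimes L_i)=\delta_{ij}\C$. By the localization formula,
\begin{equation}\label{inverse}
(\mathbf E^{-1})_{iq}=L_i|_q/\Lambda_q,\qquad\text{where }\ \Lambda_q:=\prod_w(1-e^{-2\pi\ii w}).
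\end{equation}
Note that $\deg\Lambda_q=N_q$.

Fix $i$, and let $k_q$ be the top $\bT$-weight in the cohomology of the derived fiber of $L_i$ at $q$. We compute the cohomology of $\mathcal G:=\bigoplus_jE_j\otimes L_i$, with shifted weights, from its local cohomology along the cells $C_q$ of $\fM^+$. If $N$ is the normal space to $C_q$ at $q$, this local cohomology is built from
$$\mathcal G|_q\otimes\C[C_q]\otimes\operatorname{Sym}(N)\otimes\det(N)[-d].$$
The coordinates on $C_q$ and the vectors in $N$ have negative weights. So the top weight of the local cohomology is exactly $k_q+\tau_q^+-N_q$.

By the second condition of Definition \ref{frobenius}, all points $q$ at which this number is maximal have the same $\mu_q$. Filter $\fM^+$ by the weights of an ample line bundle. Each stratum is a disjoint union of cells, and the maximal weight occurs on only one stratum. It therefore survives in $R\Gamma(\mathcal G)$, whose only weight is $h_i$. We conclude from \eqref{inverse} that
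$$\deg(\mathbf E^{-1})_{iq}\le k_q-N_q\leq h_i-\tau_q^+.$$

Thus the matrix $(x^{-\tau_p^+}\mathbf E_{pi}x^{h_i})$ and its inverse both have limits as $x\to\infty$. The limit of the first is invertible and has just one nonzero entry in each row, a power of $v$. The same holds for $\mathbf E'$, with the nonzero entries in the same places. Hence $U_{pp}$ tends to a power of $v$, and for $p\ne q$,
\begin{equation}\label{first}
\deg U_{pq}<\tau^+_p-\tau^+_q=(s,\mu_p-\mu_q)+\tfrac12(1-\tfrac1\ell)(N_p-N_q).
\end{equation}
Inverting $\bT$ gives the limit at $x=0$ and the bound $\deg\overline{U_{pq}}<\tau^-_p-\tau^-_q$. Exchanging $\fM$ and $\fM'$ gives the same bounds for $U^{-1}$.

The map $U$ preserves the Euler form $\sum_p\overline{F|_p}\,F'|_p/\Lambda_p$. Therefore $U_{pq}=\Lambda'_p\,\overline{(U^{-1})_{qp}}/\Lambda_q$, which gives
\begin{equation}\label{second}
\deg U_{pq}<N_p-N_q+\tau_q^--\tau_p^-=(s,\mu_p-\mu_q)+\tfrac12(1+\tfrac1\ell)(N_p-N_q).
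\end{equation}
The average of \eqref{first} and \eqref{second} is the first inequality of the lemma. The second follows by inverting $\bT$.
\end{proof}

\section{Parallel transport}
In this section we prove Theorem \ref{main}. We keep the assumptions of Section \ref{sec:degrees}, and use primes for objects attached to $\fM'$.

\subsection{Growth estimates}
Fix $s\in\fa$, put $t=2\pi\ii s$, and fix a sufficiently small value of $b$. Choose an ample line bundle whose class $\theta$ is nonzero on every nonzero difference $\mu_p-\mu_q$.

The zeros of the functions $k+\theta|_p-\theta|_q$ and $k+w$, for $k\in\Z$, lie close to $\frac1M\Z$ for some positive integer $M$, unless the function is independent of $a$. We choose $M$ to work for both $\fM$ and $\fM'$. The {\bf good circles} $|a|=(j+\frac12)/M$, for large integers $j$, stay a fixed distance from these zeros.

Call a matrix-valued function of $a$ {\bf tame} if it has the following three properties.
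\begin{itemize}
\item It is bounded by $\exp(C|a|\log|a|)$ on the good circles.
\item It grows at most polynomially along the four rays $|\operatorname{Re}a|=|\operatorname{Im}a|$.
\item As $a\to-\ii\infty$, it tends to a diagonal matrix with entries $e^{\kappa_pb}$, where $\kappa_p$ is independent of $b$.
\end{itemize}
Products of tame matrices are tame. The matrix $\Phi^{-1}$ is tame, since $\Phi^0=1$.

\begin{lemma}\label{tameP}
The matrices $P(t)$ and $P(t)^{-1}$ are tame.
\end{lemma}

\begin{proof}
By \eqref{detP} and Cramer's rule, it is enough to treat $P(t)$. For $r\ge0$ put $R(r):=P(t-r\theta)$. This half-line lies in the tube, and
\begin{equation}\label{ode}
\frac{dR}{dr}=[\theta,R]+b\,Q_\theta(t-r\theta)R .
\end{equation}
For $r>0$ expand $R=\sum R_ke^{-kr}$ and $Q_\theta=\sum Q_je^{-jr}$. By Lemma \ref{product}, the $Q_j$ are bounded uniformly in $j$ and in $|a|\geq1$. Equation \eqref{recursion} becomes
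\begin{equation}\label{line}
(k+\theta|_p-\theta|_q)\,(R_k)_{pq}=-b\sum_{j=1}^k(Q_jR_{k-j})_{pq}.
\end{equation}

On the good circles the factors on the left are bounded away from zero, so $\|R_k\|\le C^k$. Thus $R(r_0)$ is uniformly bounded for some large $r_0$. The coefficients of \eqref{ode} are $O(|a|)$, so $\|R(0)\|\le e^{C|a|}$.

When $|\operatorname{Re}a|\le|\operatorname{Im}a|$, the factors on the left of \eqref{line} have modulus at least $k/2$. Then $\|R_k\|\le\frac Ck\sum_{j<k}\|R_j\|$, whence
\begin{equation}\label{majorant}
\sum_k\|R_k\|e^{-kr}\le(1-e^{-r})^{-C}.
\end{equation}
At $r=1/|a|$ this is polynomially bounded in $|a|$. Solving \eqref{ode} from there to $r=0$ costs only a bounded factor.

Finally, let $a\to-\ii\infty$. By \eqref{line}, the entries of $R_k$ with $\mu_p\neq\mu_q$ tend to zero. By \eqref{unbroken} and induction on $k$, so do the other off-diagonal entries, and the limits of the diagonal entries satisfy a scalar recursion. The termwise bound behind \eqref{majorant} allows us to sum these limits. For fixed $r>0$, the matrix $R(r)$ thus tends to the diagonal matrix with entries
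\begin{equation}\label{limit}
\exp\Big(-b\int_r^\infty Q^0_\theta(t-r'\theta)_{pp}\,dr'\Big).
\end{equation}

Let $J$ be the real diagonal matrix with entries $(\theta,\mu_p)$. For imaginary $a$, the matrix $e^{raJ}$ is unitary. By \eqref{ode}, the conjugate $e^{-raJ}R(r)e^{raJ}$ then satisfies a linear equation whose coefficients are bounded independently of $a$. It therefore differs from $R(0)$ by $O(r)$, uniformly in $a$. Conjugation by $e^{raJ}$ fixes diagonal matrices, so $R(0)$ tends to the value of \eqref{limit} at $r=0$.
\end{proof}

\begin{lemma}\label{tameW}
The matrix $W:=e^{-\Phi(t)}\,\hG'\,U\,\hG^{-1}e^{t}$ is tame.
\end{lemma}

\begin{proof}
By \eqref{inverse}, the entries of $U$ are Laurent polynomials divided by the $\Lambda_q$. The bound on good circles then follows from Stirling's formula and the reflection formula.

Suppose that $a\to\infty$ with $|\operatorname{Re}a|\le|\operatorname{Im}a|$. For a tangent weight $w$ with $m_w>0$,
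$$\Gamma(1+w)\Gamma(1+h-w)=\frac{\Gamma(1+w)}{\Gamma(w-h)}\cdot\frac{\pi}{\sin\pi(w-h)}\ \sim\ \frac{\pi\,(m_wa)^{1+h}}{\sin\pi(w-h)}.$$
The powers of $a$ cancel in $\hG'_p/\hG_q$. In the lower half plane, where $x\to\infty$, we find that
$$W_{pq}\sim c_{pq}\;x^{-(s,\mu_p-\mu_q)-(N_p-N_q)/2}\;U_{pq}$$
with $c_{pq}$ independent of $a$. In the upper half plane, where $x\to0$, the same holds with the sign of $N_p-N_q$ reversed.

The numbers $m_w$ at $p$ are the same for $\fM$ and $\fM'$, so $c_{pp}$ is the exponential of a multiple of $b$. By Lemma \ref{degrees}, in each of the two sectors the off-diagonal entries of $W$ tend to zero, and the diagonal entries tend to exponentials of multiples of $b$.
\end{proof}

\subsection{Transport through a tube}
\begin{theorem}\label{transport}
We have $\Phi\,\Psi(t)=\Psi'(t)\,U$ for all $t\in\fp_\R+2\pi\ii\,\fa$.
\end{theorem}

\begin{proof}
Both sides are holomorphic in $t$, so we may assume that $t\in2\pi\ii\,\fa$. Put
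$$\Theta:=\Phi^{-1}\,\Psi'(t)\,U\,\Psi(t)^{-1}=\Phi^{-1}\,P'(t)\,W\,P(t)^{-1}.$$
We must show that $\Theta=1$.

We first claim that the matrices $\Theta_\pm:=\Sigma_\pm^{-1}\Theta\Sigma_\pm$ are entire functions of $(a,b)$. They are meromorphic, with poles on rational affine lines. Since $U$ takes $K(\fM^\pm)$ to $K(\fM'^{\pm})$, Proposition \ref{analytic} shows that they are holomorphic at the origin. Since $U$ takes $K(\fM(\xi))$ to $K(\fM'(\xi))$, the same proposition shows that they are holomorphic at every generic $\xi$. A rational line either passes through the origin or contains a generic point, so no such line can be a polar divisor. This proves the claim.

Now fix a small $b$. By Lemmas \ref{tameP} and \ref{tameW}, the matrix $\Theta$ is tame. Hence $\Theta_\pm$ is an entire function of $a$ of order at most one, with polynomial growth along four rays that cut the plane into right angles. By the Phragm\'en--Lindel\"of principle, it is a polynomial. Lemma \ref{rigidity} now shows that $\Theta$ is diagonal, with entries $e^{\kappa_pb}$. By analytic continuation this holds for all $b$.

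To find the $\kappa_p$, expand at the origin. By \eqref{recursion}, the part of $P$ that raises cohomological degree by two is $-b\sum e^{(t,\beta)}S_\beta$. This kills $1$, and so does its analytic continuation. Hence, modulo classes of degree at least four,
$$\Psi(t)[E_i]\equiv\rk(E_i)\big(1-t+\Gamma'(1)\,dh\big)+2\pi\ii\,c_1(E_i),$$
where $dh=c_1(T\fM)$. By Lemma \ref{divisors}, the class $\Phi^{-1}\Psi'(t)[E'_i]$ has the same expansion. But this class is $\Theta\,\Psi(t)[E_i]$. Restricting to $p$ gives $\rk(E_i)\,\kappa_pb=0$, so $\kappa_p=0$.
\end{proof}

\begin{example}
Let $\fM=T^*\C P^1$, with $\bT$ acting on the tangent spaces with weights $\pm1$. The walls are the integers in $\fp_\R=\R$. For $0<k<\ell$, the bundle $\cO\oplus\cO(1)$ is a Frobenius bundle of slope $k/\ell$, with $V_0$ and $V_1$ having $\ell-k$ and $k$ terms.

The flat section attached to $\cO(j)$ is described by a Barnes integral, whose integrand is $e^{(2\pi\ii j-t)y}$ times a product of four Gamma functions of $y$. The integral converges when $|j-\operatorname{Im}t/2\pi|<1$. Closing the contour on one side or the other gives the series for $\fM$ or for its flop. Thus $\cO$ and $\cO(1)$ pass unchanged through the tube over $(0,1)$, as Theorem \ref{transport} asserts.
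\end{example}

\subsection{The groupoid action}
Suppose, as in the conjecture, that for every alcove $\fa$ we are given a Frobenius bundle on $\fM$ with slope in $\fa$, together with a matched bundle on every flop. Let $D_\fa$ be the bounded derived category of finitely generated equivariant modules over their common endomorphism algebra. For alcoves $\fa$ and $\fa'$ and a flop $\fM'$, the {\bf wall-crossing functor} is the composition
\begin{equation}\label{wc}
D_\fa\ \xrightarrow{\ \sim\ }\ D^b\Coh^G(\fM')\ \xrightarrow{\ \sim\ }\ D_{\fa'}.
\end{equation}
By Theorem \ref{transport}, the map $\Phi^{-1}\Psi'(t)$ identifies the Grothendieck group $K(D_\fa)$ with a $\Z[x^{\pm1},v^{\pm1}]$-lattice of flat sections of $\nabla$ over the tube of $\fa$. This identification does not depend on $\fM'$.

\begin{corollary}\label{monodromy}
Consider a path from $2\pi\ii\,\fa$ to $2\pi\ii\,\fa'$ whose interior lies in the large radius region of $\fM'$. Parallel transport along it is the map $K(D_\fa)\to K(D_{\fa'})$ induced by \eqref{wc}. Consequently, the monodromy of $\nabla$ on the torus $\fp/2\pi\ii\operatorname{Pic}(\fM)$ is generated by wall-crossing functors and tensor products with line bundles, and it preserves $K(\fM)$.
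\end{corollary}

\begin{proof}
Theorem \ref{transport} implies that $\Phi$ intertwines the connections of $\fM$ and $\fM'$. So for $F\in K(\fM')$, the section $\Phi^{-1}\Psi'(t)F$ is flat and single-valued on the large radius region of $\fM'$. At the two ends of the path it corresponds to the images of $F$ in $K(D_\fa)$ and $K(D_{\fa'})$. This proves the first statement.

The fundamental groupoid of the complement of the complex walls is generated by the paths that join adjacent alcoves and pass to one side of the wall between them \cite{Sa}. Such a path may be taken to leave $2\pi\ii\,\fp_\R$ in a generic real direction, so that its interior lies in the large radius region of some flop. The remaining loops on the torus come from translations. For a line bundle $L$ with its chosen linearization, the definition of $\Psi$ gives
$$\Psi\big(t+2\pi\ii\,c_1(L)\big)(F\otimes L)=\Psi(t)F$$
on the large radius region of $\fM$. So translations act by tensor product with line bundles.
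\end{proof}

\end{document}
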